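# On the Hardness of Approximating the Orthogonality Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract**

The *orthogonality dimension* of a graph is the least $r$ for which its vertices can be assigned nonzero $r$-dimensional vectors, with adjacent vertices receiving orthogonal ones. It is the positive semidefinite version of *minrank*, the parameter that governs linear index coding. Chawin and Haviv (2023) proved that it is NP-hard to approximate within any constant factor. They asked whether, like the chromatic number, it is hard to approximate within $n^{1-\varepsilon}$ on $n$ vertex graphs.

We prove that it is, over both $\mathbb R$ and $\mathbb C$, unless NP has quasi-polynomial time algorithms. For every $\varepsilon>0$ we obtain the following results:

1. There is a deterministic quasi-polynomial time reduction from 3SAT to distinguishing graphs of chromatic number at most $n^{\varepsilon}$ from graphs of orthogonality dimension at least $n^{1-\varepsilon}$.

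2. No algorithm, whatever its running time, approximates the quantum chromatic number within $n^{1-\varepsilon}$.

The proof uses an entropy bound that resembles an observation of Haviv and Langberg, that a short linear index code must rely on vectors of high Hamming weight. We use this bound together with a condenser that withstands quantum side information.

# 1 Introduction

An *orthogonal representation* of a graph $G$ over $\mathbb F\in\{\mathbb R,\mathbb C\}$ assigns a unit vector $u_v\in\mathbb F^r$ to every vertex $v$, so that adjacent vertices get orthogonal vectors. The least possible $r$ is the *orthogonality dimension* $\xi_{\mathbb F}(G)$. For example, a proper coloring with $r$ colors gives a representation by standard basis vectors, so $\xi_{\mathbb F}(G)\le\chi(G)$.

These representations were introduced by Lovász [28] in his work on the Shannon capacity. Their dimension determines the exact one-way quantum communication complexity of promise equality problems [33], and computing it is a special case of positive semidefinite matrix completion [9]. The Gram matrix of a representation has a nonzero diagonal and vanishes on the edges of $G$. The least rank of an arbitrary matrix with these two properties is the minrank of $\overline G$, which is the optimal length of a linear index code for $\overline G$ [4].

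The computational difficulty of the orthogonality dimension was pointed out by Lovász, Saks and Schrijver [29] in 1989. Peeters [31] proved that computing it is NP-hard, and Golovnev and Haviv [18] extended this to approximation factors below $3/2$. Chawin and Haviv [8] showed that for every large constant $k$ it is NP-hard to distinguish $\xi_{\mathbb R}(G)\le k$ from $\xi_{\mathbb R}(G)\ge 2^{(1-o(1))k/2}$.

Much more is known for the chromatic number, which is NP-hard to approximate within $n^{1-\varepsilon}$ by the work of Håstad [20], Feige and Kilian [17], and Zuckerman [34]. This does not carry over directly, since $\xi_{\mathbb F}(G)$ can be logarithmic in $\chi(G)$. The following question was raised in [8], together with its analogue for minrank:

*Is the orthogonality dimension of an $n$ vertex graph hard to approximate within $n^{1-\varepsilon}$?*

## 1.1 Our Contribution

Our lower bounds go through the *projective packing number* $\alpha_p(G)$, a relaxation of the independence number, and they also apply to the *quantum chromatic number* $\chi_q(G)$ (see Definition 2.1). Directly from the definitions,

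$$\frac{n}{\alpha_p(G)}\le\xi_{\mathbb C}(G)\le\xi_{\mathbb R}(G)\le\chi(G)\qquad\text{and}\qquad\frac{n}{\alpha_p(G)}\le\chi_q(G)\le\chi(G).\tag{1}$$

**Theorem 1.1.** *For every $\varepsilon>0$ there is a deterministic quasi-polynomial time algorithm that maps a 3CNF formula to an $n$ vertex graph $G$ such that*

1. *if the formula is satisfiable then $\chi(G)\le n^\varepsilon$, and*
2. *otherwise $\alpha_p(G)\le n^\varepsilon$, and hence $\xi_{\mathbb R}(G)\ge\xi_{\mathbb C}(G)\ge n^{1-\varepsilon}$.*

*Consequently, unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{\operatorname{polylog}n})$, for no $\varepsilon>0$ can $\xi_{\mathbb R}$ or $\xi_{\mathbb C}$ be approximated in polynomial time within $n^{1-\varepsilon}$.*

The exponent is optimal, as a factor of $n$ is trivial. The assumption is stronger than $\mathsf P\ne\mathsf{NP}$, and the theorem does not cover minrank. We return to both points in Section 7.

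Deciding whether $\chi_q(G)\le k$ is known to be undecidable for every $k\ge3$ (see [26]). Our reduction shows that even very rough approximation is impossible.

**Theorem 1.2.** *For every $\varepsilon>0$ there is a computable map from Turing machines to graphs such that the resulting $n$ vertex graph satisfies $\chi_q(G)\le n^\varepsilon$ if the machine halts, and $\chi_q(G)\ge n^{1-\varepsilon}$ otherwise.*

**The approach.** Haviv and Langberg [21] bound the minrank of a random graph in two steps. First, a linear index code of length $r$ can serve at most half of the receivers by vectors of Hamming weight at most $\frac n{2r}$. Second, a vector of high weight is unlikely to fit inside a random neighborhood. A union bound over all codes then gives $r=\Omega(\sqrt n)$, which Golovnev, Regev and Weinstein [19] improved to $\Omega(n/\log n)$.

Our first step resembles theirs, with entropy in place of weight. Choose a uniform vertex $A$ and regard $u_A$ as the state of a quantum system $Q$. If a measurement of $Q$ in some basis returns $y$, the posterior distribution of $A$ is proportional to the squared magnitudes of the codeword $(\langle y,u_v\rangle)_v$. These codewords are spread out, in the strong sense that $H(A|Q)\ge\log\frac nr$.

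For our second step, we have no random edges to use. Instead we pull $G$ back from a base graph $G_0$ along a few explicit maps. We show that if $H(A|Q)\ge\varepsilon\log n$, then a constant part of the state is so spread out that $Q$ knows only $O(1)$ bits about the image of $A$ under one of the maps. The graph $G_0$ is built so that this yields a good entangled strategy for a label cover game.

**Earlier ideas that we use.** The maps follow the plan of Zuckerman's disperser [34], namely a condenser with a constant number of outputs (see also [5]) followed by an expander walk. The condenser is that of Li and Zhong [27], who analyzed it for classical sources. We instantiate it with monotone expanders, following their use by Dvir and Shpilka [15], and our analysis is in the spirit of polarization [1]. The base graph combines the shape of Håstad's test [20], randomized labelings as in [17], and the use of Russo's formula for intersecting families by Dinur and Safra [12]. The main new work is the analysis of these objects in the presence of $Q$, where one cannot condition on the side information.

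## 1.2 Outline

Section 2 collects definitions and tools. Section 3 constructs the base graph, and Section 4 analyzes the condenser. Section 5 combines them into a reduction from entangled label cover. Section 6 supplies hard label cover instances and proves Theorems 1.1 and 1.2. Section 7 lists open questions.

# 2 Preliminaries

All Hilbert spaces are finite dimensional and all logarithms are to base 2. The trace norm and the Frobenius norm are denoted by $\|\cdot\|_1$ and $\|\cdot\|_2$. A *measurement* is a family of positive semidefinite operators with sum at most $I$, where the missing part counts as failure. It is *projective* if it consists of projections with sum $I$.

**Definition 2.1** (see [7, 30]). *A* packing *of a graph $G$ is a family of orthogonal projections $(P_v)_{v\in V(G)}$ on some $\mathbb C^r$ with $P_uP_v=0$ for all adjacent $u,v$. Its* value *is $\frac1r\sum_v\operatorname{tr}P_v$, and $\alpha_p(G)$ is the supremum of the values. The number $\chi_q(G)$ is the least $k$ for which there are $k$ packings $(P_{v,c})_v$, $c\in[k]$, on a common space with $\sum_cP_{v,c}=I$ for every $v$.*

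In dimension one, the last condition describes a proper coloring with $k$ colors.

**Definition 2.2.** *A* source *on a finite set $V$ is a block diagonal density matrix $\rho=\bigoplus_{v\in V}\rho_v$. It describes a classical variable $A\in V$ together with a quantum system $Q$. Its* overlap *with a family of projections $(P_v)$ is $\operatorname{tr}(\rho\Pi)$, where $\Pi=\bigoplus_vP_v$.*

A function of $A$ defines a new source, obtained by adding up blocks. We write $H$, $I(\cdot:\cdot|\cdot)$ and $D$ for von Neumann entropy, conditional mutual information and relative entropy. The following is our counterpart of [21, Lemma 4.2].

**Claim 2.3.** *For every packing of value $\beta>0$ there is a source with overlap $1$ and $H(A|Q)\ge\log\beta$.*

**Proof:** Take $\rho=\Pi/\operatorname{tr}\Pi$. Then $H(AQ)=\log(r\beta)$ and $H(Q)\le\log r$. ∎

We freely use the chain rule, strong subadditivity and data processing (see [32]), and the fact that $\rho\le g\sigma$ implies $D(\rho\|\sigma)\le\log g$. For a state $\rho$, an operator $\sigma\ge0$ of trace at most 1 and a projection $\Lambda$, data processing gives

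$$D(\rho\|\sigma)\ge\operatorname{tr}(\rho\Lambda)\cdot\log\frac1{\operatorname{tr}(\sigma\Lambda)}-1.\tag{2}$$

Let $B$ be a bit with side information $Z$, in the state $\omega_0\oplus\omega_1$. If $B$ can be guessed from $Z$ with error probability at most $e$, then

$$1-2\|\omega_0-\omega_1\|_1\le H(B|Z)\le2\sqrt e.\tag{3}$$

The upper bound follows from Fano's inequality. The lower bound holds even for min-entropy, because both blocks are at most $\frac12(\omega_0+\omega_1+|\omega_0-\omega_1|)$.

**Theorem 2.4** ([16]). *For every state $\rho_{BCZ}$ there is a channel $\mathcal R$ from $Z$ to $CZ$ such that $\frac12\|\rho_{BCZ}-\mathcal R(\rho_{BZ})\|_1\le\sqrt{I(B:C|Z)}$.*

**Definition 2.5.** *A* label cover instance *$\Phi$ consists of a bipartite graph, a rational probability distribution of full support on its edges, nonempty finite label sets $\Sigma_w$, and a map $\pi_{uv}:\Sigma_v\to\Sigma_u$ for every edge with left end $u$ and right end $v$. Its* width *is $\max_w|\Sigma_w|$. Two provers receive the ends of a random edge, and win if they answer labels $y,z$ with $\pi_{uv}(z)=y$. The supremum of their winning probability using entanglement is $\operatorname{val}^*(\Phi)$.*

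*An* $r$-dimensional solution *assigns a projective measurement $(E^v_z)_{z\in\Sigma_v}$ on $\mathbb C^r$ to every right vertex, subject to the following condition. Whenever $v,v'$ are neighbors of $u$, the operators $E^v_z$ and $E^{v'}_{z'}$ commute, and their product is zero unless $\pi_{uv}(z)=\pi_{uv'}(z')$.*

A one-dimensional solution is a labeling that satisfies all edges. An $r$-dimensional solution of $\Phi$ gives an $r^k$-dimensional solution of the parallel repetition $\Phi^{\otimes k}$.

**Theorem 2.6** ([13]). *There are constants $c,c'>0$ such that for every label cover instance $\Phi$ and every $k$, $\operatorname{val}^*(\Phi^{\otimes k})\le\big(1-c'(1-\operatorname{val}^*(\Phi))^c\big)^{k/2}$.*

Finally, write $\langle X\rangle=\langle\psi|X|\psi\rangle$ for the provers' state $\psi$. Let $(J_a)$ be a measurement and let $F_a$ be Hermitian operators with $\sum_aF_a^2\le I$. Then $(F_a^2)$ is a measurement, and by Cauchy–Schwarz,

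$$\sum_a\langle F_a^2\otimes J_a\rangle\ge\Big(\sum_a\langle F_a\otimes J_a\rangle\Big)^2.\tag{4}$$

# 3 The Base Graph

This section turns a label cover instance into a graph. A solution gives a kind of fractional coloring with $K$ colors. If the entangled value is small, a system that overlaps with a packing must know much more than $\log K$ bits about the vertex.

**Theorem 3.1.** *For every $\eta\in(0,1)$ and $C\ge1$ there are a power of two $K\ge2$, a constant $\zeta>0$, and an algorithm that maps a label cover instance $\Phi$ to a graph $G_0$ on $\{0,1\}^b$, with $b$ even. The algorithm runs in polynomial time for every fixed width, and the following hold.*

1. *Suppose $\Phi$ has an $r$-dimensional solution. Then every vertex $x$ has a projective measurement $(E_{x,\lambda})_\lambda$ on $\mathbb C^r$ with at most $2^b$ outcomes, and there is a random set $\mathcal I$ containing each pair $(x,\lambda)$ with probability at least $1/K$, such that $E_{x,\lambda}E_{x',\lambda'}=0$ whenever both pairs are in $\mathcal I$ and $x,x'$ are adjacent.*
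2. *Suppose $\operatorname{val}^*(\Phi)\le\zeta$. Let $\omega$ be a source on $\{0,1\}^b$ such that $\omega_x\le K^C2^{-b}\sigma$ for some state $\sigma$ and all $x$. Then the overlap of $\omega$ with every packing of $G_0$ is less than $\eta$.*

We start with a lemma that extracts a measurement from an operator valued intersecting family. A *mixed random subset* of a finite set is obtained by choosing $\theta\in[\frac14,\frac12]$ uniformly, and then including each element independently with probability $\theta$.

**Lemma 3.2.** *Let $(P_R)_{R\subseteq\Omega}$ be projections with $P_R\le P_{R'}$ for $R\subseteq R'$, and $P_RP_{R'}=0$ for disjoint $R,R'$. There is a measurement $(\operatorname{Inf}_w)_{w\in\Omega}$ such that, for a mixed random subset $T$ and every $Y\subseteq\Omega$,*

$$\mathbb E\,P_{T\cap Y}\le4\sum_{w\in Y}\operatorname{Inf}_w.$$

**Proof:** Let $\partial_w(T)$ be the projection $P_{T\cup\{w\}}-P_{T\setminus\{w\}}$, and put $\operatorname{Inf}_w=\int_{1/4}^{1/2}\mathbb E_\theta\,\partial_w(T)\,d\theta$. Russo's formula $\sum_w\mathbb E_\theta\,\partial_w(T)=\frac d{d\theta}\mathbb E_\theta P_T$ shows that $\sum_w\operatorname{Inf}_w\le I$.

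Fix $\theta$. Let $T'$ agree with $T$ outside $Y$, omit $T\cap Y$, and include each element of $Y\setminus T$ independently with probability $\frac\theta{1-\theta}$. Then $T'$ is distributed like $T$. Since $(P_T-P_{T'})P_{T\cap Y}=P_{T\cap Y}$, we have $P_{T\cap Y}\le(P_T-P_{T'})^2$. Expand $T\mapsto P_T$ in the orthonormal $\theta$-biased Fourier basis, with Hermitian coefficients $\widehat P_W$. Then

$$\mathbb E_\theta(P_T-P_{T'})^2=2\sum_W\Big(1-\big(\tfrac{-\theta}{1-\theta}\big)^{|W\cap Y|}\Big)\widehat P_W^2\le4\sum_{w\in Y}\sum_{W\ni w}\widehat P_W^2=4\theta(1-\theta)\sum_{w\in Y}\mathbb E_\theta\,\partial_w(T).$$

Use $4\theta(1-\theta)\le1$ and average over $\theta$. ∎

**Proof of Theorem 3.1:** Let $\beta=2^{-2(4C+1)/\eta}$ and let $p\le\beta/8$ be a power of $\frac12$. Put $K=\frac2p\cdot8^m$ and $g=2K^C/\eta$, with $m$ large enough that $\log g\le4Cm$. Let $\zeta=(\beta/9g)^2$. None of these constants depends on the width $M$ of $\Phi$.

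*The construction.* For an integer $N$, a *test* $x=(u,S,v_1,T_1,\dots,v_m,T_m)$ is drawn from the following distribution $\nu$.

- Choose the left end $u$ of a random edge, and a set $S\subseteq\Sigma_u\times[N]$ containing each element independently with probability $p$.
- Independently for each $j\in[m]$, choose the right end $v_j$ of a random edge conditioned on $u$, and a mixed random subset $T_j$ of $\Omega_{v_j}=\Sigma_{v_j}\times[N]\times[N]$.

Associate with the test the sets

$$R_j=\{(z,i,i')\in T_j:(\pi_{uv_j}(z),i)\in S\}.$$

A test is *balanced* if $S$ contains at least $pN/2$ elements $(y,\cdot)$ for every $y$, and each $T_j$ contains at least $N/8$ elements $(z,i,\cdot)$ for every $z,i$. In a balanced test all the $R_j$ are nonempty. By Hoeffding's inequality, a test is unbalanced with probability at most $Me^{-p^2N/2}+mMNe^{-N/32}$. Choose $N$ to make this at most $\frac1{2g}$.

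Let $b$ be the least even integer for which $2^b$ is at least $M^m$ and at least $2g$ times the number of tests. The graph $G_0$ has $\lfloor2^b\nu(x)\rfloor$ copies of each balanced test $x$, and is padded to $2^b$ vertices by isolated vertices. The padding is at most a $1/g$ fraction of the vertices. Copies of $x$ and $x'$ are adjacent if, for some $j$, $v_j=v'_j$ and $R_j\cap R'_j=\emptyset$.

*Item 1.* Give a copy of $x$ the joint measurement of the commuting measurements $E^{v_1},\dots,E^{v_m}$, keeping only the outcomes $\lambda=(z_1,\dots,z_m)$ with a nonzero projection. For such an outcome all the labels $\pi_{uv_j}(z_j)$ coincide.

Choose $i,i_1,\dots,i_m\in[N]$ uniformly and independently, and put $(x,\lambda)$ in $\mathcal I$ if $(z_j,i,i_j)\in R_j$ for all $j$. By balance, this has probability at least $\frac p2\cdot8^{-m}=1/K$. If two pairs in $\mathcal I$ have tests that are adjacent through the index $j$, then $z_j\ne z'_j$, so their projections are orthogonal. Padding vertices get the trivial measurement and are always included.

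*Item 2.* Suppose the overlap is at least $\eta$. The padding has $\omega$-weight at most $K^C/g=\eta/2$. Discard it, merge the copies of each test by adding their blocks and taking the span of their projections, and renormalize. We obtain a source $\omega$ on the balanced tests with $\omega_x\le g\nu(x)\sigma$ and overlap at least $\eta/2$ with a packing $(P_x)$.

Let $Z=(u,S)$ and $Z_j=(v_j,T_j)$. Let $\omega^j$ be the source of $(Z,Z_j)$. Let $\widetilde\omega^j$ be obtained from the source of $Z$ by drawing a fresh $Z_j$ from $\nu(\cdot|Z)$. Then

$$D(\omega^j\|\widetilde\omega^j)=\mathbb E_\omega\log\frac1{\nu(Z_j|Z)}-H(Z_j|ZQ).$$

Under $\nu$, the $Z_j$ are independent given $Z$. Subadditivity of conditional entropy therefore gives

$$\sum_jD(\omega^j\|\widetilde\omega^j)\le D(\omega\|\nu\otimes\sigma)-D(\omega_{ZQ}\|\nu_Z\otimes\sigma)\le\log g\le4Cm.$$

Fix $j$ with $D(\omega^j\|\widetilde\omega^j)\le4C$.

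For $R\subseteq\Omega_v$, let $P^v_R$ project onto the span of the ranges of $P_x$ over the balanced tests with $v_j=v$ and $R_j\subseteq R$. These projections satisfy the assumptions of Lemma 3.2, which gives measurements $\operatorname{Inf}^v$. The overlap of $\omega^j$ with $(P^{v_j}_{R_j})$ is at least $\eta/2$. By (2), the overlap of $\widetilde\omega^j$ with the same family is at least $\beta$.

For $a=(y,i)\in\Sigma_u\times[N]$ define

$$J^u_a=\mathbb E_{v|u}\sum_{z:\,\pi_{uv}(z)=y}\ \sum_{i'}\operatorname{Inf}^v_{(z,i,i')}.$$

Lemma 3.2 now gives $\sum_{u,S}\operatorname{tr}\big(\omega_{u,S}\sum_{a\in S}J^u_a\big)\ge\beta/4$. Since $\sum_aJ^u_a\le I$ and $p\le\beta/8$,

$$\sum_{u,S}\sum_a(\mathbf 1_{a\in S}-p)\operatorname{tr}(\omega_{u,S}J^u_a)\ge\beta/8.\tag{5}$$

As $\omega_{u,S}\le g\nu(u,S)\sigma$, we can write $\omega_{u,S}=g\nu(u,S)\sqrt\sigma F_{u,S}^{\mathsf T}\sqrt\sigma$ with $0\le F_{u,S}\le I$. Put $F^u_a=\mathbb E_S(\mathbf 1_{a\in S}-p)F_{u,S}$. Bessel's inequality gives $\sum_a(F^u_a)^2\le I$. Let $\psi$ be the purification of $\sigma$ for which $\langle F\otimes J\rangle=\operatorname{tr}(\sqrt\sigma F^{\mathsf T}\sqrt\sigma J)$. By (5) and (4),

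$$\mathbb E_u\sum_a\langle(F^u_a)^2\otimes J^u_a\rangle\ge\Big(\mathbb E_u\sum_a\langle F^u_a\otimes J^u_a\rangle\Big)^2\ge\Big(\frac\beta{8g}\Big)^2>\zeta.$$

Let the provers measure $((F^u_a)^2)_a$ and $\operatorname{Inf}^v$, and answer the first coordinates of their outcomes. They win with probability greater than $\zeta$, a contradiction. ∎

# 4 Condensing against Quantum Side Information

This section raises the entropy rate of a source from $\varepsilon$ to nearly 1. The source has to be modified along the way, since it might be uniform with probability $\varepsilon$ and constant otherwise. What matters is that the overlap we retain does not depend on the final rate.

**Theorem 4.1.** *For all $\varepsilon,\delta\in(0,1)$ there are integers $h,t_0$ with the following property. For every sufficiently large multiple $L$ of $2^h$, one can construct in time $2^{O(L)}$ a family of at most $t_0$ linear maps on $\mathbb F_2^L$, each with output length between $L/2^h$ and $L$, such that the following holds.*

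*Let $\rho$ be a source on $\mathbb F_2^L$ with $H(A|Q)\ge\varepsilon L$ and overlap $1$ with a family $(P_a)$. Then there are a map $c$ in the family, of output length $\ell$, and a source $\rho'$ on $\mathbb F_2^L$ with overlap at least $\varepsilon^2/32$ with $(P_a)$, such that $H(c(A)|Q)_{\rho'}\ge(1-\delta)\ell$.*

The intuition comes from classical sources. Split the string into halves $X,Y$ and reveal them bit by bit. If adding $Y_j$ to $X_k$ gains no entropy over either bit, then the two bits are both already known or both uniform. If this holds along the edges of an expander, almost all the bits are in the same one of these two situations. Conditioning on a single bit being unknown then makes almost all of them uniform. In the quantum case, we replace the event that a bit is known by a least squares predictor.

## 4.1 Predictors

Fix a source $\rho$. On Hermitian operators $F=\bigoplus_aF_a$, use the positive semidefinite form $\langle F,F'\rangle_\rho=\operatorname{Re}\operatorname{tr}(\rho FF')$ and its seminorm $\|\cdot\|_\rho$. For a function $Z$ of $A$, let $\mathcal H_Z$ consist of the operators whose block $F_a$ depends only on $Z(a)$. For a bit $B$ that is a function of $A$, put $\chi_B=\bigoplus_a(-1)^{B(a)}I$.

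Let $\operatorname{pred}(B|Z)$ be an element of $\mathcal H_Z$ nearest to $\chi_B$. It is unique up to an operator of seminorm zero. We choose it with spectrum in $[-1,1]$, which is possible because truncating eigenvalues to this interval does not increase the distance to $\chi_B$. Define the *score*

$$\operatorname{sc}(B|Z)=\chi_B\cdot\operatorname{pred}(B|Z).$$

If a bit $B'$ is a function of $Z$, multiplication by $\chi_{B'}$ is an isometry that preserves $\mathcal H_Z$. Hence, up to seminorm zero,

$$\operatorname{sc}(B+B'|Z)=\operatorname{sc}(B|Z).\tag{6}$$

**Lemma 4.2.** *If $Z$ is a function of $Z'$ and $\iota=H(B|ZQ)-H(B|Z'Q)$, then*

$$\|\operatorname{sc}(B|Z)-\operatorname{sc}(B|Z')\|_\rho^2\le4\sqrt\iota.$$

**Proof:** Apply Theorem 2.4 to the systems $B$, $Z'$ and $ZQ$. We may assume that the channel $\mathcal R$ begins by measuring the classical system $Z$. Let $F'=\operatorname{pred}(B|Z')$ and $F=\mathcal R^*(F')\in\mathcal H_Z$. Kadison's inequality gives $F^2\le\mathcal R^*(F'^2)$. Since $0\le(\chi_B-F')^2\le4I$,

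$$\|\chi_B-F\|_\rho^2\le\operatorname{tr}\big(\mathcal R(\rho_{BZQ})(\chi_B-F')^2\big)\le\|\chi_B-F'\|_\rho^2+4\sqrt\iota.$$

The same bound then holds with $\operatorname{pred}(B|Z)$ in place of $F$. As $\mathcal H_Z\subseteq\mathcal H_{Z'}$, the lemma follows from Pythagoras' theorem. ∎

## 4.2 The Condenser

We need monotone expanders, whose existence was proved by Bourgain and Yehudayoff.

**Theorem 4.3** ([6]). *There are constants $d$ and $c>0$ such that for every sufficiently large $\ell$ there are strictly increasing partial maps $\varphi_1,\dots,\varphi_d$ from $[\ell]$ to $[\ell]$ with $|\bigcup_i\varphi_i(W)|\ge(1+c)|W|$ whenever $|W|\le\ell/2$.*

We may assume that one of the maps is the identity. An increasing partial map is determined by its domain and image, so such a family can be found by exhaustive search in time $2^{O(\ell)}$. For any vectors $v_1,\dots,v_\ell,w_1,\dots,w_\ell$ in a real inner product space,

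$$\mathbb E_{j,k\in[\ell]}\|v_k-w_j\|^2\le\frac{O(1)}\ell\sum_i\sum_{j\in\operatorname{dom}\varphi_i}\|v_{\varphi_i(j)}-w_j\|^2.\tag{7}$$

Indeed, the terms of the identity map let us replace $w_j$ by $v_j$ on both sides. What remains is the spectral gap of the graph with edges $\{j,\varphi_i(j)\}$, which follows from Cheeger's inequality.

Let $T_i$ be the $\ell\times\ell$ binary matrix with ones at the positions $(\varphi_i(j),j)$. The *children* of a string $(X,Y)\in\mathbb F_2^\ell\times\mathbb F_2^\ell$ are

$$X,\qquad Y,\qquad X+T_iY,\qquad Y+T_i^{\mathsf T}X\qquad(i\in[d]).$$

**Proof of Theorem 4.1:** Let $\kappa=\varepsilon^2/32$, let $\gamma\le\varepsilon/2$ be a sufficiently small constant, and put $h=\lceil1/\gamma\rceil$. The family consists of the maps from $A$ to its descendants of depth at most $h$.

The *rate* of a descendant is its entropy given $Q$ divided by its length. Starting at $A$, move to a child as long as this increases the rate by more than $\gamma$. After fewer than $h$ moves we reach a string $(X,Y)$ of length $2\ell$ and rate $\theta\ge\varepsilon$ whose children all have rate at most $\theta+\gamma$. Any two children that together determine $(X,Y)$ then have mutual information at most $2\gamma\ell$ given $Q$.

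*The scores are nearly equal.* Put

$$v_k=\operatorname{sc}(X_k|X_{<k},Y),\qquad w'_j=\operatorname{sc}(Y_j|X,Y_{<j}),\qquad w_j=\operatorname{sc}(Y_j|Y_{<j}).$$

Fix $i$ and let $S=X+T_iY$. For $j\in\operatorname{dom}\varphi_i$ write $k=\varphi_i(j)$, $B_j=X_k+Y_j=S_k$ and $Z_j=(X_{<k},Y_{<j})$. By monotonicity, $S_{<k}$ is a function of $Z_j$. Also, $(S_{<k},Y)$ and $(X_{<k},Y)$ determine each other. Hence

$$H(B_j|Z_jQ)-H(B_j|X_{<k}YQ)\le I(S_k:Y|S_{<k}Q).$$

The right-hand sides sum to at most $I(S:Y|Q)\le2\gamma\ell$. By (6), Lemma 4.2 and concavity of the square root,

$$\sum_j\|v_{\varphi_i(j)}-\operatorname{sc}(B_j|Z_j)\|_\rho^2\le4\ell\sqrt{2\gamma}.$$

The symmetric argument, with the children $Y+T_i^{\mathsf T}X$ and $X$, gives the same bound on $\sum_j\|w'_j-\operatorname{sc}(B_j|Z_j)\|_\rho^2$. The children $Y$ and $X$ give the same bound on $\sum_j\|w_j-w'_j\|_\rho^2$. Thus (7) yields

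$$\mathbb E_{j,k}\|v_k-w_j\|_\rho^2=O(\sqrt\gamma).$$

*Choosing one bit.* Let $e_j=\|I-w_j\|_\rho^2$. This is the squared error of $\operatorname{pred}(Y_j|Y_{<j})$, so $e_j\le1$. Measuring the sign of this predictor guesses $Y_j$ with error probability at most $e_j$. We have $H(Y|Q)\ge2\theta\ell-H(X|Q)\ge\varepsilon\ell/2$, so (3) gives $\mathbb E_j\sqrt{e_j}\ge\varepsilon/4$ and hence $\mathbb E_je_j\ge2\kappa$. At least a $\kappa$ fraction of the indices therefore have $e_j\ge\kappa$. Fix one of them for which

$$\mathbb E_k\|v_k-w_j\|_\rho^2=O(\sqrt\gamma/\kappa).\tag{8}$$

Let $F=I-w_j$. Then $F\in\mathcal H_Y$, $0\le F\le2I$ and $\operatorname{tr}(\rho F^2)=e_j$. A predictor is orthogonal to its error, so $\operatorname{tr}(\rho F)=e_j$ as well. Define the source $\rho'=F\rho F/e_j$. Since $\Pi\sqrt\rho=\sqrt\rho$,

$$e_j=\operatorname{tr}(\sqrt\rho\,\Pi F\sqrt\rho)\le\|\Pi F\sqrt\rho\|_2=\sqrt{e_j\operatorname{tr}(\rho'\Pi)}.$$

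So $\rho'$ has overlap at least $e_j\ge\kappa$.

*The entropy under $\rho'$.* Fix $k$. Let $\Delta$ be the difference of the two unnormalized states of $(X_{<k},Y,Q)$ under $\rho$ that correspond to $X_k=0$ and $X_k=1$. As $F$ acts only on $(Y,Q)$, the corresponding difference under $\rho'$ is $F\Delta F/e_j$.

The prediction error $\chi_{X_k}(I-v_k)$ is orthogonal to $\mathcal H_{(X_{<k},Y)}$. So for every $O$ in this space with operator norm at most 1,

$$\tfrac12\operatorname{tr}\big(O(F\Delta+\Delta F)\big)=\langle\chi_{X_k}F,O\rangle_\rho=\langle\chi_{X_k}(v_k-w_j),O\rangle_\rho\le\|v_k-w_j\|_\rho.$$

Hence $\|F\Delta+\Delta F\|_1\le2\|v_k-w_j\|_\rho$. In an eigenbasis of $F$ one checks that

$$F\Delta F=\int_0^\infty Fe^{-tF}(F\Delta+\Delta F)Fe^{-tF}\,dt,\qquad\int_0^\infty F^2e^{-2tF}\,dt=\frac F2\le I.$$

Thus $F\Delta F$ is the image of $F\Delta+\Delta F$ under a completely positive map that does not increase trace, and $\|F\Delta F\|_1\le2\|v_k-w_j\|_\rho$. By (3) and the chain rule,

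$$H(X|Q)_{\rho'}\ge\sum_kH(X_k|X_{<k}YQ)_{\rho'}\ge\ell\Big(1-\frac4\kappa\,\mathbb E_k\|v_k-w_j\|_\rho\Big).$$

By (8), this is at least $(1-\delta)\ell$ when $\gamma$ is small enough in terms of $\varepsilon$ and $\delta$. ∎

# 5 The $n^{1-\varepsilon}$ Gap

Theorem 4.1 leaves $Q$ with up to $\delta\ell$ bits of information, whereas Theorem 3.1 tolerates only a constant number. An expander walk bridges the two.

## 5.1 Expander Walks

For even $b$, the Margulis–Gabber–Galil graph is an explicit 8-regular multigraph on $2^b$ vertices whose nontrivial eigenvalues are at most $5\sqrt2$ in absolute value (see [22, Section 8]). For $s$ divisible by 3, its $(s/3)$th power has degree $2^s$, and its nontrivial normalized eigenvalues are at most $\lambda=2^{-s/20}$ in absolute value.

A string $X\in\{0,1\}^\ell$ describes a walk $x_0(X),\dots,x_\tau(X)$ in this power, where $\tau=\lfloor(\ell-b)/s\rfloor$. The first $b$ bits give $x_0$, the next $\tau$ blocks $i_1,\dots,i_\tau$ of $s$ bits give the steps, and any remaining bits are ignored.

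**Lemma 5.1.** *Let $\kappa\in(0,1)$, $\delta=\kappa/800$, $s\ge1/\delta$ and $\ell\ge(b+s)/\delta$. For every source with $H(X|Q)\ge(1-\delta)\ell$ there is an index $j$ with the following property. If the source of $x_j$ has overlap at least $\kappa$ with a family $(P_x)$, then some source $\omega$ on $\{0,1\}^b$ has overlap at least $\kappa/4$ with this family and satisfies $\omega_x\le\frac4\kappa2^{s/10}2^{-b}\sigma$ for some state $\sigma$ and all $x$.*

**Proof:** By the chain rule, $H(X|Q)\le H(x_0|Q)+\sum_{j<\tau}H(i_{j+1}|x_jQ)+s$. Therefore

$$\sum_{j<\tau}\Big(H(x_ji_{j+1}|Q)-\tfrac12H(x_j|Q)-\tfrac12H(x_{j+1}|Q)\Big)\ge H(X|Q)-s-b\ge(1-2\delta)s\tau.$$

Fix $j$ whose term is at least $(1-2\delta)s$. Denote the sources of $x_j$ and $x_{j+1}$ by $\rho$ and $\rho^+$. Let $x[i]$ be the $i$th neighbor of $x$, and define

$$R=\bigoplus_xR_x,\qquad R_x=2^{-s}\sum_i\sqrt{\rho^+_{x[i]}}.$$

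Consider the relative entropy between the source of $(x_j,i_{j+1})$ and $\bigoplus_{x,i}2^{-s}\sqrt{\rho^+_{x[i]}}$. Discarding $i$ cannot increase it, so

$$s-H(x_ji_{j+1}Q)+\tfrac12H(x_{j+1}Q)\ge D(\rho\|R)=\tfrac12D(\rho\|R^2)-\tfrac12H(x_jQ).$$

By the choice of $j$, this gives $D(\rho\|R^2)\le4\delta s$.

The operator $R$ is obtained by applying the normalized adjacency matrix to the blocks of $\sqrt{\rho^+}$, which has Frobenius norm 1. Let $\overline R$ have all its blocks equal to the average block of $R$. Then $\|\overline R\|_2\le\|R\|_2\le1$ and $\|R-\overline R\|_2\le\lambda$. Put $\alpha=\lambda^{-2}\overline R^2$. Its blocks are all equal, and are at most $2^{s/10}2^{-b}\sigma$ for a state $\sigma$.

Let $\Delta$ be the positive part of $\rho-\alpha$, and let $\Lambda$ project onto its support. Then $\operatorname{tr}(\Lambda\alpha)\le\operatorname{tr}(\Lambda\rho)\le1$. It follows that $\|\Lambda\overline R\|_2\le\lambda$, and so $\operatorname{tr}(\Lambda R^2)\le4\lambda^2$. By (2),

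$$\operatorname{tr}\Delta\le\operatorname{tr}(\Lambda\rho)\le\frac{4\delta s+1}{s/10-2}\le100\delta.$$

We finish with the smoothing argument of Datta and Renner [11]. Let $\Gamma=\alpha^{1/2}(\alpha+\Delta)^{-1/2}$, with the inverse taken on the support. This is a block diagonal contraction, and $\rho\le\alpha+\Delta$ gives $\Gamma\rho\Gamma^*\le\alpha$. Moreover,

$$\|(I-\Gamma)\sqrt\rho\|_2^2\le\operatorname{tr}\big((\alpha+\Delta)(2I-\Gamma-\Gamma^*)\big)=2\operatorname{tr}(\alpha+\Delta)-2\operatorname{tr}\big(\sqrt\alpha\sqrt{\alpha+\Delta}\big)\le2\operatorname{tr}\Delta\le\frac\kappa4.$$

Hence $\|\Pi\Gamma\sqrt\rho\|_2\ge\sqrt\kappa/2$. The trace of $\Gamma\rho\Gamma^*$ thus lies in $[\kappa/4,1]$, and normalizing this operator gives the required $\omega$. ∎

## 5.2 The Reduction

**Theorem 5.2.** *For every $\varepsilon\in(0,1)$ there are $\zeta>0$ and an algorithm that maps a label cover instance $\Phi$ to an $n$ vertex graph $G$, in polynomial time for every fixed width, such that*

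1. *if $\Phi$ has a solution then $\chi_q(G)\le n^\varepsilon$, and if it has a one-dimensional solution then $\chi(G)\le n^\varepsilon$, and*
2. *if $\operatorname{val}^*(\Phi)\le\zeta$ then $\alpha_p(G)\le n^\varepsilon$.*

**Proof:** Put $\kappa=\varepsilon^2/32$ and $\delta=\kappa/800$, and take $h,t_0$ from Theorem 4.1. Let $s_0\ge\max(1/\delta,4t_0/\varepsilon)$ be a multiple of 3. Apply Theorem 3.1 with $\eta=\kappa/4$ and $C=s_0+\lceil\log(4/\kappa)\rceil$, obtaining $K$, $\zeta$ and a graph $G_0$ on $\{0,1\}^b$. Put $s=s_0\log K$, so that $\frac4\kappa2^{s/10}\le K^C$.

Let $L=O(b)$ be a sufficiently large multiple of $2^h$ with $L\ge2^h(b+s)/\delta$. Let $f_1,\dots,f_t:\mathbb F_2^L\to\{0,1\}^b$ be all the compositions $x_j\circ c$, where $c$ is a map from Theorem 4.1 and $x_j$ is a position in the walk described by its output. Then

$$t\le t_0\cdot\frac{2L}s\le\frac{\varepsilon L}{2\log K}.$$

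The graph $G$ has vertex set $\mathbb F_2^L$, so $n=2^L$. Two vertices $a,a'$ are adjacent if $f_i(a)$ and $f_i(a')$ are adjacent in $G_0$ for some $i$.

For Item 1, let a *color* be a tuple $(\mathcal I_1,\dots,\mathcal I_t)$ of independent copies of the random set in Theorem 3.1. It *covers* $(a,\lambda_1,\dots,\lambda_t)$ if $(f_i(a),\lambda_i)\in\mathcal I_i$ for all $i$, which has probability at least $K^{-t}$. There are at most $2^{L+bt}$ such tuples. By the union bound, some list of $K^t(L+bt)\le n^{\varepsilon/2}\cdot2L^2\le n^\varepsilon$ colors covers all of them.

Let $P_{a,k}$ be the sum of $\bigotimes_iE_{f_i(a),\lambda_i}$ over the tuples $(a,\lambda_1,\dots,\lambda_t)$ first covered by the $k$th color. For each $k$ these projections form a packing, and $\sum_kP_{a,k}=I$. Hence $\chi_q(G)\le n^\varepsilon$. If the solution is one-dimensional, this is an ordinary coloring.

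For Item 2, suppose $G$ has a packing $(P_a)$ of value at least $n^\varepsilon$. Claim 2.3 and Theorem 4.1 give a map $c$ and a source $\rho'$ with overlap at least $\kappa$, under which $c(A)$ has rate at least $1-\delta$. Let $j$ be the index given by Lemma 5.1, and put $f=x_j\circ c$.

Let $P'_x$ project onto the span of the ranges of the $P_a$ with $f(a)=x$. This is a packing of $G_0$, and the source of $f(A)$ under $\rho'$ has overlap at least $\kappa$ with it. Lemma 5.1 yields a source with overlap at least $\eta$ whose blocks are at most $K^C2^{-b}\sigma$. By Theorem 3.1, $\operatorname{val}^*(\Phi)>\zeta$. ∎

# 6 Hard Label Cover Instances

It remains to supply inputs for Theorem 5.2. The techniques here are standard, but we need particular forms of completeness, so we give the proofs. By Naimark's theorem, we may assume that a given strategy is projective.

Associate with a prover's projective measurement $(A_a)$ the unit vector $(A_a\psi)_a$. For measurements of different provers, the inner product of these vectors is the probability that the outcomes agree. So agreement with probability $1-\eta$ means squared distance $2\eta$, and agreements can be chained by the triangle inequality. We write $\approx$ for mean squared distance $O(\eta)$.

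## 6.1 From Games to Label Cover

A *game* $\mathcal G$ is a rational distribution on finitely many *rounds* $e=(x,y,R_e)$. Alice receives $x$, Bob receives $y$, and they win if their pair of answers lies in the nonempty set $R_e$.

The instance $\Phi(\mathcal G)$ has a left vertex for each question $x$ of Alice, a right vertex for each question $y$ of Bob, and for each round a path

$$x\;-\;e_1\;-\;e_2\;-\;e\;-\;e_3\;-\;y$$

with new inner vertices. The labels of $x,e_1,e_2$ are answers to $x$, those of $e_3,y$ are answers to $y$, and those of $e$ are the pairs in $R_e$. The five edges share the weight of the round equally, and check equality of the corresponding answers. Ciardo and Mottet [10] use a similar stretching to gain commutativity.

**Lemma 6.1.** *If $\operatorname{val}^*(\Phi(\mathcal G))>1-\eta$ then $\operatorname{val}^*(\mathcal G)\ge1-O(\eta)$.*

**Proof:** Let $A^x,B^y,B^e$ be the measurements at $x,y,e$, and write $B^e_{a*}$ and $B^e_{*b}$ for the marginals of $B^e$. Chaining along the path gives $(A^x_a\psi)_a\approx(B^e_{a*}\psi)_a$ and $(B^y_b\psi)_b\approx(B^e_{*b}\psi)_b$. Applying a projective measurement preserves distances, so

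$$(A^x_aB^y_b\psi)_{a,b}\approx(A^x_aB^e_{*b}\psi)_{a,b}\approx(B^e_{*b}B^e_{a*}\psi)_{a,b}.$$

The last vector vanishes outside $R_e$. Thus the strategy $(A^x,B^y)$ loses $\mathcal G$ with probability $O(\eta)$. ∎

**Theorem 6.2** ([24]). *There is a computable map from Turing machines to games with the following properties. If the machine does not halt then $\operatorname{val}^*(\mathcal G)\le\frac12$. If it halts, there are projective measurements $A^x,B^y$ on a common space such that in every round $A^x$ and $B^y$ commute, and $A^x_aB^y_b=0$ for $(a,b)\notin R_e$.*

The measurements are those of the value-one PCC (projective, consistent and commuting) strategy of [24], restricted to the support of its state. We may assume that every $R_e$ is nonempty, since otherwise the machine does not halt and a fixed game of small value can be used.

**Proof of Theorem 1.2:** In the halting case, assign $A^x$ to $e_1$, the joint measurement of $A^x$ and $B^y$ to $e$, and $B^y$ to $y$. This is a solution of $\Phi(\mathcal G)$. In the other case, Lemma 6.1 bounds $\operatorname{val}^*(\Phi(\mathcal G))$ away from 1. Reduce it below $\zeta$ by Theorem 2.6, and apply Theorem 5.2 and (1). ∎

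## 6.2 Instances from 3SAT

We use the low individual degree test of Ji, Natarajan, Vidick, Wright and Yuen [25] on $\mathbb F_q^m$, with individual degree one. It runs one of three equally likely subtests. In one, both provers receive the same uniform point. In the other two, one prover receives a point and the other receives a line through it, which is either axis-parallel or drawn from an explicit distribution of "diagonal" lines.

A point is answered by a field element, and the two kinds of lines by polynomials of degree at most 1 and $m$, respectively. The test checks that the answers agree at the point. Answering according to a fixed multilinear polynomial always passes.

**Theorem 6.3** ([25]). *There is a constant $c\ge2$ such that the following holds for all large $m$ and all powers of two $q\ge m^c$. If a projective strategy passes the test with probability at least $1-m^{-c}$, then Bob has a projective measurement whose outcome is a multilinear polynomial $g$, such that for a uniform point $p$, $g(p)$ equals Alice's answer to $p$ with probability at least $1-1/m$.*

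Call a label cover instance *$k$-quadratic* if its labels are binary vectors of length at most $k$, its left label sets are full vector spaces, its right label sets are solution sets of quadratic equations over $\mathbb F_2$, and its maps $\pi_{uv}$ are linear.

**Lemma 6.4.** *A 3CNF formula can be mapped in quasi-polynomial time to a $k$-quadratic instance, with $k$ polylogarithmic in the size of the formula, that has a one-dimensional solution if the formula is satisfiable and has entangled value at most $\frac12$ otherwise.*

**Proof:** By the PCP theorem [3, 2], we may start from a system of quadratic equations over $\mathbb F_2$, each on three variables and satisfiable on its own. Either the system is satisfiable, or every assignment violates a constant fraction of it. Index the variables by points of $\{0,1\}^m$, with $m$ logarithmic, and let $q$ be the least power of two with $q\ge m^c$. Fix distinct $t_1,t_2,t_3\in\mathbb F_q$ and an $\mathbb F_2$-linear map $\operatorname{bit}:\mathbb F_q\to\mathbb F_2$ with $\operatorname{bit}(1)=1$.

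With probability $\frac12$, the game $\mathcal G$ runs the above test. Otherwise it picks a random equation, with variables $p_1,p_2,p_3$, a uniform curve $\gamma:\mathbb F_q\to\mathbb F_q^m$ of degree at most 3 with $\gamma(t_i)=p_i$, and a uniform $t\notin\{t_1,t_2,t_3\}$. Alice receives the equation and $\gamma$, and answers a polynomial $f$ of degree at most $3m$. Bob receives the point $\gamma(t)$, which is uniform. They win if Bob answers $f(t)$ and the bits $\operatorname{bit}(f(t_i))$ satisfy the equation. The multilinear extension of a satisfying assignment wins every round.

Suppose a strategy wins with probability at least $1-\frac12m^{-c}$. Chain Alice's curve measurement, Bob's point measurement, Alice's point measurement, and the measurement of Theorem 6.3. This shows that $f(t)=g(\gamma(t))$ with probability $1-o(1)$. The pair $(f,g)$ is obtained without knowledge of $t$, and $3m=o(q)$, so $f=g\circ\gamma$ with probability $1-o(1)$. The distribution of $g$ does not depend on the equation. Hence some assignment satisfies a $1-o(1)$ fraction of the equations.

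For an unsatisfiable formula, Lemma 6.1 therefore gives $\operatorname{val}^*(\Phi(\mathcal G))\le1-\Omega(m^{-c})$. The instance $\Phi(\mathcal G)$ is $\operatorname{poly}(m)$-quadratic and has size $2^{\operatorname{poly}(m)}$. The same holds after $\operatorname{poly}(m)$ parallel repetitions, which suffice by Theorem 2.6. ∎

We next reduce the width using the quadratic code of [2] and Fourier sampling as in [23]. A related answer reduction appears in [14].

**Lemma 6.5.** *A $k$-quadratic instance $\Phi$ can be mapped in time $\operatorname{poly}(|\Phi|,2^{k^2})$ to an instance $\Phi'$ of width at most $32$. If $\Phi$ has a one-dimensional solution then so does $\Phi'$, and if $\operatorname{val}^*(\Phi')>1-\eta$ then $\operatorname{val}^*(\Phi)\ge1-O(\sqrt\eta)$.*

**Proof:** Let $\mathcal L_v$ be the space of functions $\Sigma_v\to\mathbb F_2$ given by polynomials of degree at most 2. A random right vertex of $\Phi'$ consists of a random edge $uv$ of $\Phi$ and the following independent uniform choices: a linear form $h$ on $\Sigma_u$, two linear forms $g,g'$ in the coordinates of $\Sigma_v$, and two functions $f_0,f_1\in\mathcal L_v$. Put

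$$F=(h\circ\pi_{uv},\,g,\,g',\,gg',\,1).$$

The labels of this vertex are the values $(f_0(z),f_1(z),F(z))$ for $z\in\Sigma_v$.

The left vertices are the pairs $(u,h)$ and the pairs $(v,f)$ with $f\in\mathcal L_v$, and their labels are bits. With probability $\frac12$ the edge leads to $(u,h)$ and checks the value of $h\circ\pi_{uv}$. Otherwise it leads to $(v,f_i+c\cdot F)$, for uniform $i\in\{0,1\}$ and $c\in\mathbb F_2^5$, and checks the value of this function. A labeling that satisfies $\Phi$ gives one that satisfies $\Phi'$ by evaluation.

Take a strategy that wins with probability at least $1-\eta$. Let $O_{u,h}$ and $O_{v,f}$ be the $\pm1$ observables of the left prover. Let $W_c$ be the right prover's observable $(-1)^{c\cdot a}$, where $a$ is his claimed value of $F$. For a linear functional $\alpha$ on $\mathcal L_v$, put

$$M^v_\alpha=\Big(\mathbb E_f(-1)^{\alpha(f)}O_{v,f}\Big)^2.$$

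These operators sum to $I$ by Parseval's identity, and

$$\widetilde O_{v,f'}:=\sum_\alpha(-1)^{\alpha(f')}M^v_\alpha=\mathbb E_f\,O_{v,f}O_{v,f+f'}.$$

The checks at $f_i$ and $f_i+c\cdot F$ give $O_{v,f_i}O_{v,f_i+c\cdot F}\psi\approx W_c\psi$ for both values of $i$. The vectors for $i=0$ and $i=1$ are therefore close to each other. Averaging the second over $f_1$, on which the first does not depend, gives

$$\widetilde O_{v,c\cdot F}\psi\approx W_c\psi.\tag{9}$$

If the left prover measures $M^v$, then $\Pr[\alpha(F)=a]=\mathbb E\langle\widetilde O_{v,c\cdot F}\otimes W_c\rangle\ge1-O(\sqrt\eta)$. On this event, $\alpha(1)=1$ and $\alpha(gg')=\alpha(g)\alpha(g')$. Given $v$, the outcome $\alpha$ is independent of $g,g'$, and a nonzero bilinear form over $\mathbb F_2$ is nonzero on at least a quarter of its inputs. So with probability $1-O(\sqrt\eta)$, these identities hold for all $g,g'$. Then $\alpha$ is evaluation at a point $z$. This point lies in $\Sigma_v$, because the polynomials that define $\Sigma_v$ are zero in $\mathcal L_v$.

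Now let $c=(1,0,0,0,0)$, and let $\overline W_{u,h}$ be the average of $W_c$ conditioned on $(u,h)$. The check at $(u,h)$ gives $W_c\psi\approx O_{u,h}\psi$, and averaging gives $\overline W_{u,h}\psi\approx O_{u,h}\psi$. Together with (9),

$$1-O(\sqrt\eta)\le\mathbb E\langle\widetilde O_{v,h\circ\pi_{uv}}\otimes\overline W_{u,h}\rangle=\mathbb E_{uv}\sum_y\langle J^{uv}_y\otimes\widehat W_{u,y}\rangle.$$

Here $\widehat W_{u,y}=\mathbb E_h(-1)^{h(y)}\overline W_{u,h}$, and $J^{uv}_y$ is the sum of $M^v_\alpha$ over those $\alpha$ with $\alpha(h\circ\pi_{uv})=h(y)$ for all $h$. Parseval's identity gives $\sum_y\widehat W_{u,y}^2\le I$. By (4), the measurements $(\widehat W_{u,y}^2)_y$ and $M^v$ produce valid labels $y,z$ with $\pi_{uv}(z)=y$ with probability $1-O(\sqrt\eta)$. After exchanging the roles of the provers, this is a strategy for $\Phi$. ∎

**Proof of Theorem 1.1:** Apply Lemmas 6.4 and 6.5. The result has quasi-polynomial size and width at most 32. It has a one-dimensional solution if the formula is satisfiable, and otherwise its entangled value is bounded away from 1. By Theorem 2.6, a constant number of repetitions brings this value below $\zeta$ while keeping the width constant. Now apply Theorem 5.2 and (1). The resulting gap is $n^{1-2\varepsilon}$, and $\varepsilon$ is arbitrary. ∎

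# 7 Concluding Remarks and Open Questions

We showed that the orthogonality dimension over $\mathbb R$ and $\mathbb C$ is hard to approximate within $n^{1-\varepsilon}$ (Theorem 1.1), and that the same approximation of the quantum chromatic number is uncomputable (Theorem 1.2).

The only super-polynomial step in the proof of Theorem 1.1 is Section 6.2. By Theorem 5.2 and Lemma 6.1, the assumption $\mathsf P\ne\mathsf{NP}$ would suffice given NP-hardness of the following problem: distinguish games with constant answer size that have a perfect classical strategy from games whose entangled value is bounded away from 1.

Our proof does not answer the question of [8] for minrank. It relies on positivity throughout, beginning with the view of a representation as a quantum state. The Hamming weight argument of [21] works over every field, and it would be interesting to find versions of Theorems 3.1 and 4.1 that do so too.
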